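# Rational Learning and Trembling-Hand Perfect Equilibrium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the experiments of patient Bayesian learners justify trembling-hand perfection in general extensive-form games. Agents are randomly matched to play a finite game of perfect recall. Their planning horizons are comparable to their lifetimes, and their payoffs differ by an arbitrarily small perturbation with a density. As lifetimes grow and the perturbation then vanishes, the outcomes that steady states can approach are exactly the weakly sequential equilibrium outcomes (Reny, 1992). For generic payoffs, these are exactly the trembling-hand perfect outcomes of the strategic form (Selten, 1975). Information may be imperfect, players may move many times, and priors may be correlated. We also obtain a learning foundation for the player-compatible equilibrium of Fudenberg and He (2021).

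## 1 Introduction

Selten (1975) refined Nash equilibrium by requiring robustness to rare mistakes. Fudenberg and He (2021) propose reading these "trembles" as the experiments of agents who are learning how others play. They rank different players' experimentation rates in a class of factorable games and build the ranking into *player-compatible equilibrium* (PCE). They leave two steps open. One is to go beyond factorable games. The other is to show that the rest of society learns to respond optimally to the experiments, so that steady states approach a tremble-based equilibrium at all. Whether steady-state learning supports a refinement of Nash equilibrium was already asked by Fudenberg and Levine (1993), and the answers so far concern special games or feedback structures.

This paper gives an answer for every finite game of perfect recall. We study steady states in which agents experiment optimally, plan over horizons comparable to their lifetimes, and have slightly different payoffs, as in Harsanyi (1973). Theorem 1 shows that the limit outcomes are exactly the weakly sequential ones. For generic payoffs, they are exactly the outcomes of strategic-form perfect equilibria. The supporting trembles are built from the steady-state frequencies of experiments, so comparisons between those frequencies carry over. In this way Theorem 3 derives PCE from learning.

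The difficulty is that one agent can face decisions of very different importance. With horizon $L$, she may move $L$ times at one information set. She may move about $\log L$ times at a second, reached when an opponent experiments, and $\log\log L$ times at a third, reached when someone experiments in response to an experiment. Always erring at the third costs less than learning at the first, so bounds on total regret say nothing about it. She might even err there on purpose, to gather information for a more important decision. Theorem 2 shows that optimal learners nevertheless choose correctly at all of these scales.

Payoff heterogeneity does not itself produce the refinement. Its support can be so small that incredible threats remain equilibria of the perturbed game. In proving that limit outcomes are weakly sequential, we use it only to ensure that almost no agent faces an exact tie. We do not settle the case of identical agents who face ties in the limit.

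### 1.1 Related Work

#### 1.1.1 Refinements

Reny (1992) weakens sequential equilibrium (Kreps and Wilson, 1982) by requiring a strategy to be optimal only at information sets that it does not itself preclude. The static facts we use about this concept are known. Dilmé (2025) relates it to purification and, for generic payoffs, to strategic-form perfection. Our genericity argument follows Blume and Zame (1994). The populations we construct to support a given equilibrium adapt an idea of Fudenberg, Kreps, and Levine (1988). Our main contribution is the other direction: every limit of optimal learning satisfies the refinement.

#### 1.1.2 Learning Foundations

Fudenberg and Kreps (1988, 1995) identify experimentation as the link between learning and equilibrium in extensive-form games. Fudenberg and Levine (1993) obtain Nash equilibrium when lifetimes grow much faster than patience, and Fudenberg and He (2026a) remove the restriction on rates. Under the original order of limits, false beliefs can persist two steps off the path (Fudenberg and Levine, 2006; see Li and Pan, 2026, for a converse). Fudenberg and He (2018) derive a refinement for signaling games. Clark, Fudenberg, and He (2022) show that learning need not respect forward induction, and obtain refinements when entire strategies are observed.

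The closest paper is Fudenberg and He (2026b), whose balance condition on patience and lifetimes we adopt. Without payoff heterogeneity, they characterize learning in generic signaling games. They also obtain subgame perfection in perfect-information games where nobody moves twice on a path, and show that it can fail with repeated moves. Our result identifies what survives with repeated moves and imperfect information. Like them, we order decisions by frequency, compare the optimal policy with direct sampling, and redefine play at information sets that are almost never reached. Comparisons between true and subjective likelihoods appear in Fudenberg and Levine (1993) and Fudenberg and He (2026a). The new tool here is an iteration that replaces a bound on an experienced agent's regret by a power of its logarithm.

## 2 Perfect and Weakly Sequential Equilibrium

### 2.1 Games and Feedback

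There are finitely many players $i$, each with a finite collection $\mathcal H_i$ of information sets. Nature also has finitely many information sets, where it uses fixed, totally mixed probabilities. Each information set $h$ has a finite set $A_h$ of at least two actions.

The leading case is a single game tree of perfect recall whose terminal node everyone observes. To cover the coarser feedback in Fudenberg and He (2021) as well, we let each player have her own tree.

**Definition 1.** Player $i$'s *view* $\Gamma_i$ is a finite tree whose decision nodes are labeled by information sets and whose branches are labeled by the corresponding actions. No path meets an information set twice, and every member of $\mathcal H_i$ appears in $\Gamma_i$. For each player $j$ and $h\in\mathcal H_j$:

- **(V1)** The sequence of $j$'s earlier moves is the same at all nodes labeled $h$, in all views.
- **(V2)** If a profile of actions, including Nature's, reaches $h$ in some view, then it reaches $h$ in $\Gamma_j$.

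Player $i$ observes the terminal node of $\Gamma_i$, and her payoff $u_i$ is a function of that node. The *outcome* of a strategy profile is the list of distributions it induces on the terminal nodes of the views. In the leading case all views coincide and this is the usual notion. A property holds for *generic* payoffs if it holds outside a closed set of Lebesgue measure zero.

A pure strategy *allows* a node or an own information set if it makes all of the player's moves on the way there. It *uses* $(I,a)$ if it allows $I$ and chooses $a$ at $I$. We identify strategies that use the same pairs, and write $\mathbb S_i$ for the resulting set. By (V1), each mixed strategy has a behavior strategy that is equivalent to it in every view.

Fix a player, and let $\theta\in\Theta=\prod_h\Delta(A_h)$ describe the behavior of everyone else, including Nature. Let $q_x(\theta)$ be the product of their move probabilities on the path to node $x$. For her information set $I$, put $w_I(\theta)=\sum_{x\in I}q_x(\theta)$. This is the probability of reaching $I$ when she allows it, and it weakly decreases along her sequence of moves.

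A *plan* at $I$ specifies actions at $I$ and at her later information sets. For totally mixed $\theta$, let $V_I(p;\theta)$ be the expected payoff of plan $p$ conditional on reaching $I$. The *local loss* of action $a$ is
$$d_I(a;\theta)=\max_pV_I(p;\theta)-\max_{p:\,p(I)=a}V_I(p;\theta).$$
Backward induction over her information sets gives
$$\max_{s'}u_i(s',\theta)-u_i(s,\theta)=\sum_{(I,a)\text{ used by }s}w_I(\theta)\,d_I(a;\theta).\tag{1}$$
If $s$ allows $I$, the terms for $I$ and its successors sum to $w_I(\theta)[\max_pV_I(p;\theta)-V_I(s;\theta)]$.

### 2.2 Equilibrium Concepts

**Definition 2.** A totally mixed profile $\sigma$ is *$\epsilon$-perfect* if every strategy with probability above $\epsilon$ is a best reply. It is *$\epsilon$-sequential* if every pair used by such a strategy has local loss at most $\epsilon$. As $\epsilon\to0$, limits of $\epsilon$-perfect profiles are *perfect equilibria*, and limits of $\epsilon$-sequential profiles are *weakly sequential equilibria*.

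The first is Selten's concept for the strategic form. The second is Reny's, expressed in mixed strategies. The following known facts connect them. All proofs are in the Appendix.

**Proposition 1.** *(a) A profile that is $\epsilon$-sequential for $u$ is $\epsilon$-perfect for some $u'$ with $\|u'_i-u_i\|_\infty\le|\mathcal H_i|\epsilon$ for all $i$.*

*(b) For generic $u$, weakly sequential and perfect equilibria coincide. This remains true if the approximating profiles in both definitions must satisfy any given list of inequalities of the form $\sigma_i(s_i)\ge\sigma_j(s_j)$.*

## 3 Steady-State Learning

Each role is filled by a unit mass of agents, who are randomly matched every period. An agent survives to the next period with probability $\gamma<1$ and is otherwise replaced by a newborn. She has patience $\delta\le1$, so her effective discount factor is $\beta=\delta\gamma$ and her *horizon* is $L=1/(1-\beta)$.

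An agent's *type*, fixed for life, consists of a payoff function $v$ on the terminal nodes of her view and a prior on $\Theta$. As in Fudenberg and He (2026a), each prior has a density relative to some product of Dirichlet distributions that is bounded above and away from zero. Priors may be correlated across information sets and may differ across agents.

A *population* $F=(F_i)$ specifies the distribution of types in each role. We assume that the distribution of $v$ under each $F_i$ has a Lebesgue density, with no restriction on its support.

Agents believe that $\theta$ is constant over time. Each follows a policy that maximizes her expected discounted payoff, with ties broken in any way that is measurable in her type. Write $s_t$ for her strategy at age $t$. A profile $\sigma$ is a *steady state* if
$$\sigma_i(s)=\int(1-\gamma)\sum_{t\ge0}\gamma^t\,\mathbb P_{\sigma_{-i}}(s_t=s)\,dF_i\qquad\text{for all }i\text{ and }s\in\mathbb S_i.\tag{2}$$
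The right side is continuous in $\sigma$, so steady states exist by Brouwer's theorem.

A sequence $(\delta_n,\gamma_n)\to(1,1)$ is *balanced* if $(1-\delta_n)/(1-\gamma_n)$ is bounded. This includes $\delta_n=1$, where agents maximize expected lifetime payoffs.

**Definition 3.** A *limit outcome* of $F$ is a limit of steady-state outcomes along a balanced sequence. An outcome is *learnable* for $u$ if it is a limit of limit outcomes of populations $F^k$ whose payoff distributions converge weakly to the point masses at the $u_i$.

**Theorem 1.** *In every finite game of perfect recall:*

*(a) Every learnable outcome is a weakly sequential equilibrium outcome.*

*(b) Every weakly sequential equilibrium outcome is learnable.*

*(c) For generic payoffs, an outcome is learnable if and only if it is the outcome of a trembling-hand perfect equilibrium of the strategic form.*

Part (a) applies to all priors in our class and to every way of shrinking the heterogeneity. Part (b) chooses the payoff distributions, and may give a vanishing share of agents payoffs far from $u$. It works for any priors in the class and any balanced sequence.

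## 4 Examples

**Example 1 (The chain store).** An incumbent faces finitely many entrants in turn, and all past moves are observed (Selten, 1978). In each market, the entrant and incumbent get $(0,2)$ without entry, $(1,1)$ if entry is accommodated, and $(-1,-1)$ if it is fought. The incumbent's payoffs add across markets. Complete deterrence is a Nash outcome, and remains one when every agent's payoffs are perturbed slightly.

The only learnable outcome is that everyone enters and is accommodated. To see this, fix a weakly sequential equilibrium, and consider the histories allowed by strategies in the incumbent's support. Suppose that at such histories after market $t$, entrants enter and these strategies accommodate. A support strategy that fights in market $t$ then earns $-1$ there and $1$ in each later market. Always accommodating earns at least $1$ in every market, so such a strategy cannot have zero local losses. Hence support strategies accommodate in market $t$, and entrant $t$ enters. Backward induction and Theorem 1(a) give the claim. ♦

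**Example 2 (Subgame perfection).** Player 1 chooses Out, giving $(2,2)$, or In. Player 2 then chooses Stop, giving $(1,2)$, or Go. After Go, player 1 chooses between $a$, giving $(3,3)$, and $b$, giving $(0,0)$. Backward induction selects (In, Go, $a$). But (Out, Stop) is perfect in the strategic form, supported by trembles onto (In, $b$). So Out is learnable, and Theorem 1(a) cannot be strengthened to subgame perfection. Fudenberg and He (2026b) give a game where subgame perfection fails through experimentation alone, with no unusual payoff types. ♦

## 5 Optimal Learning at Rarely Reached Information Sets

Theorem 1 rests on a result about a single agent. An *environment* is a sequence of horizons $L_n\to\infty$ and true parameters $\theta^n\to\theta^*$. We require that for each of her information sets $I$, the conditional distribution $q_x(\theta^n)/w_I(\theta^n)$ on its nodes converges to a belief $\mu_I$. We also permit $w_I(\theta^n)=0$ for all $n$, in which case $\mu_I$ is arbitrary. The *scale* of $I$ is
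$$\omega_I=L_n\,w_I(\theta^n).$$

Let $\ell_k$ be the $k$-fold iterated logarithm of $L_n$. A sequence is *substantial* if it is eventually at least $\ell_k$ for some $k$. It is *negligible* if, for every $k$, it is eventually at most $\ell_k$. Every sequence is negligible or has a substantial subsequence.

Evaluate plans at $I$ using the belief $\mu_I$ and continuation play $\theta$. The *margin* $m_{I,a}(\theta)$ is the value of the best plan that starts with $a$, minus the value of the best plan that does not. It is continuous on $\Theta$. For a collection $\mathcal K$ of others' information sets, let
$$\Theta_{\mathcal K}=\{\theta:\theta_h=\theta^*_h\text{ for all }h\in\mathcal K\}.$$

**Definition 4.** The agent's payoffs are *nondegenerate* if, for all $I$, $a$, and $\mathcal K$, zero is not a local minimum value of $m_{I,a}$ on $\Theta_{\mathcal K}$.

**Lemma 1.** *In any environment, almost every payoff function is nondegenerate.*

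When $\mathcal K$ contains all of the others' information sets, nondegeneracy says $m_{I,a}(\theta^*)\ne0$. So each $I$ has a unique best action $a_I^*$ in the limit. Write $m_I=m_{I,a_I^*}$, and let $s^*$ be the strategy that takes these actions.

**Theorem 2.** *Fix a prior, an environment, nondegenerate payoffs, and an optimal policy for each $n$. Suppose $s^*$ allows $I$ and $\omega_I$ is substantial.*

*(a) For every $b>0$, the expected number of periods $t\le bL_n$ in which the agent's strategy does not use $(I,a_I^*)$ is $o(L_n)$.*

*(b) Let $\mathcal N$ be a collection of others' information sets, each of which she observes a negligible expected number of times in the first $L_n$ periods. Then $m_I(\theta)\ge0$ for every $\theta$ that agrees with $\theta^*$ outside $\mathcal N$.*

Part (a) gives optimality at rare decisions. Part (b) says that these decisions remain optimal however others play at information sets the agent almost never sees. To prove Theorem 1(a), we keep steady-state play wherever the number of visits per lifetime is substantial and substitute equilibrium play elsewhere. Part (b) ensures that the substitution upsets nobody's incentives.

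Here is the idea of the proof of Theorem 2. We first show that the agent's expected future regret is much smaller than the loss she expects from repeating her current strategy forever, whenever that loss is large. A supermartingale argument then shows that large expected losses cannot last long. The error in this argument is the logarithm of a likelihood ratio between her beliefs and the truth, initially of order $\log L$. But an agent with small losses rarely experiments, and this keeps the likelihood ratio more nearly constant. The error falls to order $\log\log L$, and the argument can be repeated.

## 6 Learning and Player-Compatible Equilibrium

Fudenberg and He (2021) write $s_i\succsim s_j$ when the following holds. If $s_j$ is a best reply for $j$ to a totally mixed correlated profile, then $s_i$ is the unique best reply for $i$ to every such profile with the same marginal on third parties. A PCE is a limit of equilibria of games in which each strategy $s$ must have probability at least $\boldsymbol\epsilon(s)>0$. These bounds tend to zero and satisfy $\boldsymbol\epsilon(s_i)\ge\boldsymbol\epsilon(s_j)$ whenever $s_i\succsim s_j$.

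**Definition 5.** The pair $(s_i,s_j)$ is *comparable* in a population if:

1. Players $i$ and $j$ each have one information set, at the root of their views, and the game is isomorphically factorable for them. Thus after playing $s$, player $i$ sees the actions at a fixed collection $D_i[s]$ of information sets, which determine and are revealed by her payoff. These collections are disjoint across $s$, and likewise for $j$. There is a bijection $\varphi:\mathbb S_i\to\mathbb S_j$ with $\varphi(s_i)=s_j$ such that $D_i[s]$ and $D_j[\varphi(s)]$ contain the same third-party information sets.
2. All types of $i$ and $j$ have priors that are independent across information sets and agree on those third-party sets. They follow Gittins index policies with $\delta<1$.
3. The ranking $s_i\succsim s_j$ holds for almost every pair of types.

Theorem 2 of Fudenberg and He (2021) states that under these conditions, against any fixed profile, $i$'s lifetime frequency of $s_i$ is at least $j$'s lifetime frequency of $s_j$. Hence $\sigma_i(s_i)\ge\sigma_j(s_j)$ in every steady state. We can now turn this ranking into an equilibrium prediction.

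**Theorem 3.** *Suppose an outcome is learnable through populations in which every pair in a list $\mathcal P$ is comparable. Then it is a limit of outcomes of $\epsilon$-sequential profiles, with $\epsilon\to0$, that satisfy $\sigma_i(s_i)\ge\sigma_j(s_j)$ for all $(s_i,s_j)\in\mathcal P$. If $u$ is generic and $\mathcal P$ includes every pair ranked by $\succsim$ under $u$, it is a PCE outcome.*

**Example 3 (The restaurant game).** In this game from Fudenberg and He (2021), a critic and a diner each decide whether to visit a restaurant, which chooses high or low quality. High quality costs the restaurant $1$ more per customer, but gains it $5$ if the critic comes. A customer gets $y>1/2$ from high quality and $x<-1$ from low quality, less $1/2$ if both come. The critic gets an extra $1$ for visiting. Staying home pays $0$ and reveals nothing. In the restaurant's view, its information set is reached only if someone comes.

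Suppose the customers' priors and policies satisfy condition 2, and their payoffs are all at distance less than $1/8$ from those above. Then the critic's visit and the diner's visit form a comparable pair. If their probabilities satisfy $p_c\ge p_d$, the local loss of low quality is at least $(4p_c-p_d)/(p_c+p_d)\ge3/2$. By Theorem 3, the only outcome learnable through such populations has high quality and both customers visiting. This excludes the proper equilibrium in which the restaurant stays empty. ♦

## 7 Concluding Discussion

Optimal experiments are frequent enough to play the part of Selten's trembles in any finite game of perfect recall. The appropriate concept is perfection in the strategic form. Experienced agents respond optimally to the experiments of others, but an agent who is herself experimenting need not maximize her payoff in the rest of that match.

Three questions remain. The first concerns populations with identical payoffs. Our proof covers them along any sequence of steady states for which those payoffs are nondegenerate, but this excludes limits with ties. The second is to characterize learning when every agent's payoffs are uniformly close to $u$, where more restrictions can hold. The third is whether play converges to a steady state from other initial conditions.

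# Appendix

## A Proofs for a Single Agent

**Proof of Lemma 1.** Fix $I$, $a$, and $\mathcal K$. A real function on $\Theta_{\mathcal K}$ has countably many local minimum values, since each is its minimum on some member of a countable base. Adding $z$ to the payoffs at all terminal nodes that follow $(I,a)$ adds $z$ to $m_{I,a}$. So the payoffs that violate the condition meet each line in this direction in a countable set. They form a semi-algebraic, hence measurable, set, which is null by Fubini's theorem. ∎

The rest of this section proves Theorem 2. We usually suppress $n$, and assert inequalities only for large $n$. The symbols $\mathbb P,\mathbb E$ refer to the true parameter $\theta^n$, and $\mathbb P_y,\mathbb E_y$ to the posterior after history $y$. We write $X_n=O_P(a_n)$ if $X_n/a_n$ is bounded in probability, and $o_P(a_n)$ if it tends to zero in probability. Positive constants $C,c$ may change from line to line. They may depend on the fixed data and on the number $K$ below, but not on $n$ or the history.

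Let $N_h$ and $N_{h,a}$ count the observations of $h$ and of action $a$ at $h$. We may suppose that the actions seen at $h$ are read in order from an i.i.d. sequence with law $\theta^n_h$. Updating the reference product of Dirichlet distributions gives the *Dirichlet posterior*, under which the $\theta_h$ are independent. The agent's posterior has a density relative to it that is bounded above and away from zero, uniformly in $y$.

Let $r(y,s)$ be the posterior expectation of the regret (1) of strategy $s$. Let $W(y)$ be the least posterior expected discounted sum of regrets that any continuation policy achieves. Write $y_t$ for the history at age $t$, and put
$$r_t=r(y_t,s_t),\qquad U_t=1+W(y_t).$$

### A.1 Typical Histories

If $S_j$ are the partial sums of i.i.d. Bernoulli($p$) variables, Doob's inequality gives $\mathbb E\max_{j\le k}(S_j-jp)^2\le4kp$. Summing over dyadic ranges of $1+jp$, and of $1+j$, yields
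$$\mathbb E\sup_j\frac{(S_j-jp)^2}{(1+jp)^{4/3}}\le C,\qquad \mathbb E\sup_{j\ge k}\frac{(S_j-jp)^2}{(1+j)^2}\le\frac{Cp}{1+k},\tag{3}$$
uniformly in $p$.

Throughout, $\mathcal G$ is a possibly empty set of the agent's information sets. Its members are allowed by $s^*$ and have $\omega_I\to\infty$, and it contains their own predecessors.

A strategy is *correct* if it uses $(I,a_I^*)$ for every $I\in\mathcal G$. A node is *open* if all of the agent's moves on the path to it are of this form. Correct strategies allow every open node. The *frontier* $\mathcal F$ consists of her information sets outside $\mathcal G$ whose nodes are open. Put $\Omega_I(\theta)=Lw_I(\theta)$ and
$$M=1+\max_{I\in\mathcal F}\omega_I,\qquad T(y)=\sum_{I\in\mathcal G}\mathbb E_y\big[\Omega_I(\theta)\,d_I(a_I^*;\theta)\big],$$
with $M=1$ if $\mathcal F$ is empty. By (1),
$$L\,r(y,s)\ge T(y)\quad\text{for every correct }s.\tag{4}$$

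Say that $\mathcal G$ is *learned* if, for every $b$, the number of periods $t\le bL$ with an incorrect strategy is $o_P(L)$. A history is *$K$-typical* if:

- **(T1)** $|N_{h,a}-N_h\theta^n_h(a)|\le K(1+N_h\theta_h^n(a))^{2/3}$ for all $h$ and $a$.
- **(T2)** $Lq_x(\theta^n)\le K(1+N_h)$ for every open node $x$ labeled by another player's or Nature's information set $h$.

**Lemma 2.** *Suppose $\mathcal G$ is learned. For all $a,\epsilon>0$ there is $K$ such that, with probability at least $1-\epsilon$, every $y_t$ with $t\ge aL$ is $K$-typical.*

*Proof.* The first bound in (3), applied to the sequence of draws at $h$, gives (T1) at all dates. With probability tending to one, an open node $x$ is allowed in at least $aL/2$ periods before date $aL$. In the successive periods that allow $x$, the indicators of reaching it are i.i.d. Bernoulli($q_x(\theta^n)$). The same bound therefore gives (T2) at date $\lceil aL\rceil$, and counts never decrease. ∎

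Let $\tilde m_I(\theta)$ be the margin of $a_I^*$ when the belief at $I$ is also computed from $\theta$. Then $d_I(a_I^*;\theta)=\max\{0,-\tilde m_I(\theta)\}$, and $d_I(a;\theta)\ge\tilde m_I(\theta)$ for $a\ne a_I^*$.

**Lemma 3.** *Let $y$ be $K$-typical and $I\in\mathcal G\cup\mathcal F$. Then $\mathbb E_y\Omega_I^2\le C(1+\omega_I)^2$. If $\omega_I\to\infty$, the following also hold.*

*(a) There is a set $\mathcal A_I\subseteq\Theta$ with $\mathbb P_y(\mathcal A_I^c)\le C\omega_I^{-4}$, on which $\Omega_I/\omega_I\to1$ and $\tilde m_I-m_I\to0$ uniformly.*

*(b) If $s$ uses $(I,a)$ with $a\neq a_I^*$, then $L\,r(y,s)\ge c\,\omega_I$.*

*(c) If $I\in\mathcal G$ and $\xi>0$ is fixed, then $\omega_I\mathbb P_y(m_I<-\xi)\le C(1+T(y))$, where $C$ may depend on $\xi$.*

*Proof.* Fix $k\ge2$, and let $\|\cdot\|$ be the $k$th-moment norm under the Dirichlet posterior. The beta variable $\theta_h(a)$ differs from its mean by at most $C(1+N_{h,a})^{1/2}/(1+N_h)$ in this norm. Writing $p=\theta^n_h(a)$, (T1) gives
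$$\|\theta_h(a)-p\|\le C\,\frac{(1+(1+N_h)p)^{2/3}}{1+N_h}.\tag{5}$$
We claim that for every open $x$,
$$\|Lq_x(\theta)-Lq_x(\theta^n)\|\le C(1+Lq_x(\theta^n))^{2/3}.\tag{6}$$
This is trivial at the root, and own moves do not change $q_x$. Let $x'$ follow $x$ by action $a$ at $h$, and put $Q=1+Lq_x(\theta^n)$. The right side of (5) decreases in $N_h$, so by (T2) it is at most $C(1+Qp)^{2/3}/Q$. Now
$$Lq_{x'}(\theta)-Lq_{x'}(\theta^n)=Lq_x(\theta)\,(\theta_h(a)-p)+p\,\big(Lq_x(\theta)-Lq_x(\theta^n)\big).$$
The two factors in the first term are independent. By induction the norm is at most $C(1+Qp)^{2/3}+CpQ^{2/3}$, which proves (6) for $x'$.

Summing (6) over $x\in I$ gives the second-moment bound. For (a), let $\mathcal A_I$ be the set where $\sum_{x\in I}|Lq_x(\theta)-Lq_x(\theta^n)|\le\omega_I^{3/4}$, and apply Markov's inequality with $k=48$.

Every fixed neighborhood of $\theta^*$ has posterior probability at least $c$. This can be checked one coordinate at a time: (5) handles $N_h$ above a fixed threshold, and below it there are only finitely many Dirichlet posteriors. Choose a neighborhood on which $m_I\ge m_I(\theta^*)/2>0$. Intersecting it with $\mathcal A_I$ and using (1) gives (b).

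Finally, $\Omega_I\,d_I(a_I^*;\theta)\ge\omega_I\xi/4$ on $\mathcal A_I\cap\{m_I<-\xi\}$, which gives (c). ∎

### A.2 A Bound on Future Regret

We need the large deviation principle for multinomial posteriors (see Ganesh and O'Connell, 1999). Take histories satisfying (T1) and numbers $\omega\to\infty$, with $N_h/\log\omega\to\kappa_h\in[0,\infty]$. Put
$$\Phi(\theta)=\sum_h\kappa_h\,\mathrm{KL}(\theta_h^*\,\|\,\theta_h),$$
where KL is Kullback–Leibler divergence and $0\cdot\infty=\infty\cdot0=0$. Then for closed $D$ and open $O$ in $\Theta$,
$$\limsup\frac{\log\mathbb P_y(D)}{\log\omega}\le-\inf_D\Phi,\qquad\liminf\frac{\log\mathbb P_y(O)}{\log\omega}\ge-\inf_O\Phi.\tag{7}$$

It suffices to verify this for one coordinate of the Dirichlet posterior. If $\kappa_h=0$, every nonempty open set has probability at least $ce^{-CN_h}=\omega^{-o(1)}$. Otherwise $N_h\to\infty$, and the empirical distribution $\hat p$ tends to $\theta_h^*$ by (T1). The posterior density relative to the prior is then $e^{-N_h\mathrm{KL}(\hat p\|\theta_h)}$, divided by a normalizer between $e^{-o(N_h)}$ and $1$. The upper bound follows from compactness and the joint lower semicontinuity of KL. For finite $\kappa_h$, the lower bound follows from continuity at interior points, which approximate any point of finite divergence. For $\kappa_h=\infty$, it holds because the posterior concentrates at $\theta_h^*$.

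The next lemma says that once the agent is confident that $a_I^*$ is not clearly wrong, she is, and remains, almost as confident that it is clearly right.

**Lemma 4.** *Suppose $\omega_I\to\infty$. There is $\xi>0$ such that, whenever $y$ and $y'$ satisfy (T1) and $y'$ equals or extends $y$,*
$$\mathbb P_{y'}(m_I\le\xi)\le\omega_I^{1/12}\,\mathbb P_y(m_I<-\xi)+\omega_I^{-2}.$$

*Proof.* Otherwise there is a sequence of violations with $n\to\infty$ and $\xi\to0$. Pass to a subsequence on which (7) applies with $\omega=\omega_I$ to both histories, with rate functions $\Phi\le\Phi'$. Let $\nu=\min\{\Phi'(\theta):m_I(\theta)\le0\}$, with $\nu=\infty$ if the set is empty. By (7), compactness, and lower semicontinuity,
$$\limsup\frac{\log\mathbb P_{y'}(m_I\le\xi)}{\log\omega}\le-\nu.$$
The violations therefore force $\nu\le2$.

Let $\theta^\circ$ attain the minimum, and put $\mathcal K=\{h:\kappa_h=\infty\}$, using the counts in $y$. Since $\Phi(\theta^\circ)\le\nu$, we have $\theta^\circ\in\Theta_{\mathcal K}$, and the restriction of $\Phi$ to $\Theta_{\mathcal K}$ is continuous at $\theta^\circ$. By nondegeneracy, some $\theta\in\Theta_{\mathcal K}$ has $m_I(\theta)<0$ and $\Phi(\theta)\le\nu+1/24$. By (7), the right side of the claimed inequality is at least $\omega^{-\nu+1/24-o(1)}$. This eventually exceeds the left side, a contradiction. ∎

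**Lemma 5.** *If $y$ and $y'$ are $K$-typical and $y'$ equals or extends $y$, then*
$$1+W(y')\le C\big[M^{2/3}+T(y)^{3/4}+\log(2+T(y'))\big].$$

*Proof.* Choose $\xi$ small enough for Lemma 4 to hold at every $I\in\mathcal G$. Let $k_0\ge1$ be an integer, to be chosen below. We describe a continuation policy from $y'$. It serves only as a comparison, so it may depend on $s^*$ and the scales.

A procedure starts at $I\in\mathcal G\cup\mathcal F$ once all own predecessors of $I$ have been *confirmed*. It cycles through the plans at $I$, trying one per visit. A *round* tries each plan once.

- If $I\in\mathcal F$, then after $\lceil M^{2/3}\rceil$ rounds the agent commits forever to the plan with the highest sample mean.
- If $I\in\mathcal G$, then after each round $j\ge k_0$ she estimates the margin of $a_I^*$ from the sample means. If the estimate is at least $\xi/4$, she confirms $I$. She then always plays $a_I^*$ there, leaving later choices to the procedures at her next information sets. If $I$ is unconfirmed after $k_0+\lceil\omega_I^{2/3}\rceil$ rounds, she commits to the plan with the highest sample mean.

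Fix a totally mixed $\theta$. By perfect recall, the payoffs sampled from plan $p$ are i.i.d. with mean $V_I(p;\theta)$. By (1), regret is a sum over the procedures. Sampling at $I$ costs at most $C$ per round. The final decision at $I$ costs at most $\Omega_I$ times its expected loss conditional on reaching $I$. Committing after $k$ rounds has expected conditional loss at most $Ck^{-1/2}$.

Thus $I\in\mathcal F$ contributes at most $C(M^{2/3}+\Omega_IM^{-1/3})$. By Lemma 3, the posterior mean of this is at most $CM^{2/3}$.

For $I\in\mathcal G$ we use Hoeffding's inequality. If $\tilde m_I\ge\xi/2$, the test at round $j$ fails with probability at most $Ce^{-cj}$. The expected number of rounds is then at most $k_0+C$, and commitment has probability at most $C/\omega_I$. Confirmation is costly only if $\tilde m_I<0$, in which case it has probability at most $\sum_{j\ge k_0}Ce^{-cj}\le Ce^{-ck_0}$. So $I$ contributes at most a constant times
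$$k_0+\frac{\Omega_I}{\omega_I}+e^{-ck_0}\,\Omega_I\,d_I(a_I^*;\theta)+\mathbf 1\{\tilde m_I<\xi/2\}\big(\omega_I^{2/3}+\Omega_I\omega_I^{-1/3}\big).$$

Take $k_0=\lceil c^{-1}\log(2+T(y'))\rceil$. The first three terms have posterior mean at most $C\log(2+T(y'))$. By Lemma 3 and the Cauchy–Schwarz inequality, the last has mean at most $C+C\omega_I^{2/3}\mathbb P_{y'}(m_I\le\xi)$. Lemmas 4 and 3(c) give
$$\omega_I^{2/3}\mathbb P_{y'}(m_I\le\xi)\le1+\omega_I^{3/4}\mathbb P_y(m_I<-\xi)\le1+\big(\omega_I\mathbb P_y(m_I<-\xi)\big)^{3/4}\le C(1+T(y))^{3/4}.$$
Summing over $I$ and using $M\ge1$ completes the proof. ∎

### A.3 From Subjective to True Probabilities

Let $\Lambda_t$ be the prior expected likelihood of the first $t$ periods' observations, divided by their likelihood under $\theta^n$. For any $f\ge0$,
$$\mathbb E[\Lambda_{t+1}f(y_{t+1})\mid y_t,s_t]\le\Lambda_t\,\mathbb E_{y_t}[f(y_{t+1})\mid s_t].\tag{8}$$
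The inequality can be strict only because $\theta^n$ may rule out some observations. Since $T$ is the posterior mean of a fixed nonnegative function, both $\Lambda_t$ and $\Lambda_tT(y_t)$ are nonnegative supermartingales under $\mathbb P$. We will use Ville's inequality: after any stopping time, such a process exceeds $z$ times its current value with probability at most $1/z$.

A *window* $J$ is the set of integers in $[aL,bL]$ for fixed $0<a<b$. Its first and last periods are $t_0$ and $t_1$. For a sequence $\lambda\to\infty$, let $H(\lambda)$ be the statement that for every window,
$$\max_{t\in J}\log U_t+\max_{t\in J}\big|\log(\Lambda_t/\Lambda_{t_0})\big|=O_P(\lambda).$$

**Lemma 6.** *If $H(\lambda)$ holds, then $\sum_{t\in J}r_t/U_t=O_P(\lambda)$ for every window.*

*Proof.* Maximizing expected payoff is the same as minimizing expected regret. Every history that can occur has positive prior probability, so the Bellman equation holds along the true path:
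$$W(y_t)=r_t+\beta\,\mathbb E_{y_t}[W(y_{t+1})\mid s_t].$$
Hence $\beta\,\mathbb E_{y_t}[U_{t+1}\mid s_t]\le U_t-r_t\le U_te^{-r_t/U_t}$. By (8),
$$\beta^t\Lambda_tU_t\exp\Big(\sum_{\tau<t}r_\tau/U_\tau\Big)$$
is a nonnegative supermartingale. Ville's inequality and $U_{t_1+1}\ge1$ give
$$\sum_{t\in J}\frac{r_t}{U_t}\le\log U_{t_0}+\log\frac{\Lambda_{t_0}}{\Lambda_{t_1+1}}+|J|\log\frac1\beta+O_P(1).$$
The third term is bounded. Apply $H(\lambda)$ to a slightly longer window. ∎

**Lemma 7.** *Fix a window and a deterministic sequence $B\ge2$. Suppose that for each $h$ there is a deterministic sequence $R_h\ge0$ with*
$$R_h=O_P\big(1+N_h(y_{t_0})\big),\qquad N_h(y_{t_1})-N_h(y_{t_0})=O_P(R_h+B).$$
*Then $\max_{t\in J}|\log(\Lambda_t/\Lambda_{t_0})|=O_P(\log B)$.*

*Proof.* Ville's inequality gives the upper bound on $\log(\Lambda_t/\Lambda_{t_0})$. For the lower bound we may compute $\Lambda$ from the Dirichlet prior, which changes its logarithm by a bounded amount.

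Reveal the observed actions one at a time. Let $\hat\theta_j$ be the Dirichlet posterior mean at $h$ after $j$ observations there, of which $S_{j,a}$ are of action $a$. The next observation at $h$ reduces $\log\Lambda$ by an amount with conditional mean $\mathrm{KL}(\theta_h^n\|\hat\theta_j)$.

Consider the event that (T1) holds for all $j$, whose probability is close to one for large $K$. On it, $\hat\theta_j(a)\ge c\,(\theta_h^n(a)+1/(1+j))$. Bounding KL by the chi-square divergence gives
$$\mathrm{KL}(\theta^n_h\|\hat\theta_j)\le CY_j,\qquad Y_j=\frac1{1+j}+\sum_{a:\,\theta_h^n(a)>0}\frac{(S_{j,a}-j\theta_h^n(a))^2}{(1+j)^2\,\theta_h^n(a)}.$$
By (3), $\mathbb E\sup_{j\ge k}Y_j\le C/(1+k)$.

Now sum $Y_j$ over the observations at $h$ made during the window. If $R_h\le B$, the sum is at most
$$\sum_{j<B}Y_j+O_P(B)\sup_{j\ge B}Y_j=O_P(\log B).$$
If $R_h>B$, there are $O_P(R_h)$ terms. For small fixed $\epsilon$, with probability close to one they all have $1+j\ge\epsilon R_h$, so their sum is $O_P(1)$. In either case, the sum of the conditional means is $O_P(\log B)$.

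Let $X$ be the running value of $\log(\Lambda_{t_0}/\Lambda)$. Stop when $X$ exceeds $z$, when the next observation would take the sum of conditional means above $z'$, or when the window ends. At this bounded stopping time, $\mathbb EX\le z'$ and $\mathbb E\max\{0,-X\}\le\mathbb Ee^{-X}\le1$. Thus $\mathbb P(X>z)\le(z'+1)/z$. Taking $z'$ to be a large multiple of $\log B$, and $z$ a large multiple of $z'$, proves the lemma. ∎

### A.4 The Iteration

Let $\mathcal G_\lambda$ consist of the information sets allowed by $s^*$ with $\omega_I\ge\lambda^5$. By splitting into finitely many subsequences, we may assume that $\mathcal G_\lambda$ and the ordering of the scales do not depend on $n$.

**Lemma 8.** *Suppose $H(\lambda)$ holds, and take $\mathcal G=\mathcal G_\lambda$. Then:*

*(a) $\mathcal G$ is learned.*

*(b) With probability tending to one, any given window contains a period with $T(y_t)\le\lambda^5$.*

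*(c) $H(\log\lambda)$ holds.*

*Proof.* Put $\rho_t=Lr_t$. By Lemma 6, for every window,
$$\sum_{t\in J}\rho_t/U_t=O_P(\lambda L).\tag{9}$$
If a set $\mathcal G$ is learned, Lemma 2 lets us work on the event that all histories in $J$ are $K$-typical for it. In periods with a correct strategy, (4) and Lemma 5 with $y=y'=y_t$ then give
$$U_t\le C\big(M^{2/3}+\rho_t^{3/4}\big).\tag{10}$$

(a) Begin with the empty set, which is learned. Add the members of $\mathcal G_\lambda$ in decreasing order of scale, placing predecessors first in case of ties. Suppose the current set $\mathcal G$ is learned and $I$ comes next. Then $I\in\mathcal F$ and $M=1+\omega_I$.

Consider a period in $J$ whose strategy is correct for $\mathcal G$ but does not choose $a_I^*$. Lemma 3(b) gives $\rho_t\ge cM$. By (10),
$$\rho_t/U_t\ge c\rho_t^{1/4}\ge c\lambda^{5/4}.$$
By (9), there are $O_P(L\lambda^{-1/4})=o_P(L)$ such periods. The window may start at an arbitrarily small multiple of $L$, so $\mathcal G\cup\{I\}$ is learned.

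(b) Now $\mathcal G=\mathcal G_\lambda$, so $M\le1+\lambda^5$. The same calculation shows that only $o_P(L)$ periods in $J$ have a correct strategy and $\rho_t>\lambda^5$. Hence, with probability tending to one, some period has a correct strategy and $\rho_t\le\lambda^5$. Apply (4).

(c) Let $J$ be the window for $[aL,bL]$. By (b), with probability tending to one there is a first period $\tau\in[aL/2,aL]$ with $T(y_\tau)\le\lambda^5$. Ville's inequality gives $\sup_{t\ge\tau}\Lambda_tT(y_t)/\Lambda_\tau=O_P(\lambda^5)$. Applying $H(\lambda)$ on $[aL/2,bL]$, we get
$$\max_{t\in J}\log(2+T(y_t))=O_P(\lambda).$$
Lemma 5 with $y=y_\tau$ and $y'=y_t$, followed by Lemma 6, now yields
$$\max_{t\in J}U_t=O_P(\lambda^4),\qquad\sum_{t\in J}r_t=O_P(\lambda^5).\tag{11}$$
In particular, $\max_J\log U_t=O_P(\log\lambda)$.

It remains to bound the likelihood ratio. Let $R_h$ be the sum of $Lq_x(\theta^n)$ over open nodes labeled $h$. By (T2), $R_h=O_P(1+N_h(y_{t_0}))$. The expected number of visits to these nodes during $J$ is at most $CR_h$.

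A path that reaches a node that is not open must pass through $\mathcal F$, or contain a move $a\neq a_I^*$ at some $I\in\mathcal G$. Given a typical $y_t$ and the strategy $s_t$, Lemma 3(b) bounds the probability of such a path by $C(M/L+r_t)$. By (11), these conditional probabilities sum to $O_P(\lambda^5)$ over $J$. The number of such paths is therefore $O_P(\lambda^5)$: stop just before the sum exceeds a large multiple of $\lambda^5$, and apply Markov's inequality. Lemma 7 with $B=\lambda^5$ completes the proof. ∎

**Proof of Theorem 2.** We have $U_t\le1+CL$, and Lemma 7 applies with $R_h=0$ and $B=L$. So $H(\ell_1)$ holds. By Lemma 8(c), $H(\ell_k)$ holds for every $k$.

Choose $k$ with $\omega_I\ge\ell_k$ eventually, and put $\lambda=\ell_{k+1}\le\log\omega_I$. Then $I\in\mathcal G_\lambda$, and part (a) follows from Lemma 8(a) and bounded convergence.

For (b), use the window $[L/2,L]$. The expected count of each $h\in\mathcal N$ is eventually at most $\log\lambda$. By Markov's inequality and Lemmas 2 and 8(b), there is $K$ such that for each large $n$, some $K$-typical history $y$ has $T(y)\le\lambda^5$ and $N_h\le\sqrt\lambda$ for all $h\in\mathcal N$. Pass to a subsequence on which (7) applies to these histories with $\omega=\omega_I$. Then $\kappa_h=0$ on $\mathcal N$.

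Suppose $\theta$ agrees with $\theta^*$ outside $\mathcal N$ and $m_I(\theta)<-\xi<0$. Since $\Phi(\theta)=0$, (7) gives $\mathbb P_y(m_I<-\xi)\ge\omega_I^{-o(1)}$. Lemma 3(c) then gives $1+T(y)\ge\omega_I^{1-o(1)}$. This contradicts $T(y)\le(\log\omega_I)^5$. ∎

## B Proofs for Games

### B.1 Proof of Proposition 1

(a) For a pair $(I,a)$ with local loss $d\le\epsilon$, add $d$ to its owner's payoff at every terminal node that follows $(I,a)$. This makes that local loss zero. It preserves the optimal value at $I$ and every other local loss. Do this for all such pairs and apply (1). Each path contains at most $|\mathcal H_i|$ of player $i$'s moves.

(b) By (1), $\epsilon$-perfect profiles are $\epsilon$-sequential. For the converse, fix the list of inequalities, of which there are finitely many choices. Let $X$ be the semi-algebraic set of triples $(u,\epsilon,\sigma)$ such that $\epsilon>0$ and $\sigma$ is $\epsilon$-perfect for $u$ and satisfies the inequalities.

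Hardt's triviality theorem (Bochnak, Coste, and Roy, 1998, Theorem 9.3.2) partitions payoff space into finitely many semi-algebraic pieces. Over each piece, the pair $(\overline X,X)$ is homeomorphic, preserving $u$, to the product of the piece and a fixed pair of sets. Since $X$ is dense in $\overline X$, the fiber of $X$ is dense in the fiber of $\overline X$ at any $u$ in the interior of a piece. Such $u$ are generic.

If $\sigma$ is a limit of $\epsilon$-sequential profiles for $u$ that satisfy the inequalities, part (a) gives $(u,0,\sigma)\in\overline X$. For generic $u$, it is therefore a limit of $\epsilon$-perfect profiles for $u$ itself that satisfy them. ∎

### B.2 Constructing Trembles from Steady States

**Lemma 9.** *Let $\eta>0$, and suppose that in each role at most a fraction $\eta$ of agents have $\|v-u_i\|_\infty>\eta$. Let $\sigma^n$ be steady states along a balanced sequence, and put $\zeta=L^{-2}$. Along a subsequence there are $3\eta$-sequential profiles $\tilde\sigma^n$ for $u$ whose outcomes differ from those of $\sigma^n$ by $o(1)$. If player $i$'s only information set is the root of her view, then*
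$$\tilde\sigma_i^n(s)=(1-|\mathbb S_i|\zeta)\,\sigma^n_i(s)+\zeta.\tag{12}$$

*Proof.* **Step 1: Choosing a subsequence.** Let $\pi^n$ be a behavior profile equivalent to $\sigma^n$. Let $P_n(I)$ be the probability of reaching $I$ in its owner's view. Pass to a subsequence on which every player faces an environment in the sense of Section 5, and each $LP_n(I)$ is substantial or negligible. Call $I$ *active* in the first case and *inactive* in the second. Own predecessors of active sets are active, and active sets have substantial scale. By Lemma 1, almost every type has nondegenerate payoffs.

Let $h$ be an inactive set of a player other than $i$. By (V2), the steady-state probability that $i$ observes $h$ is at most $P_n(h)$. Balance gives $(1-\gamma)\gamma^t\ge c/L$ for $t\le L$. So (2) implies
$$\int\mathbb E\,N_h(y_{\lfloor L\rfloor})\,dF_i\le CLP_n(h)=o(\ell_k)\quad\text{for every }k.$$
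Convergence in mean implies almost-everywhere convergence along a subsequence. By a diagonal argument, we may assume that these expected counts are negligible for almost every type.

**Step 2: Defining the trembles.** At each active $I$, put
$$\tilde\pi^n_I(a)=(1-|A_I|\zeta)\pi_I^n(a)+\zeta.$$
Assign each inactive set to a separate decision maker, who has its owner's payoff $u_i$ and must put probability at least $\zeta$ on every action. Complete $\tilde\pi^n$ with a Nash equilibrium among these decision makers. Let $\tilde\sigma^n$ be the mixed profile obtained by independent randomization at each information set. It is totally mixed and satisfies (12).

If no inactive set comes before a node, its probabilities under $\pi^n$ and $\tilde\pi^n$ differ by $O(\zeta)$. Apply this to the first inactive node on each path. By (V2), the probability of meeting an inactive set in any view is $O(e_n)$ under both profiles, where
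$$e_n=\zeta+\sum_{h\text{ inactive}}P_n(h).$$
So the probabilities of every node differ by $O(e_n)$, and the outcomes differ by $o(1)$. For active $I$ we have $e_n=o(P_n(I))$. Hence the belief at $I$ under $\tilde\pi^n$ has the same limit $\mu_I$ as under $\pi^n$.

**Step 3: Bounding local losses.** Suppose $s$ uses $(I,a)$ and $\tilde\sigma^n_i(s)>3\eta$ for infinitely many $n$. We show that the local loss of $(I,a)$ is at most $3\eta$ for all large such $n$.

If $I$ is inactive, then $\tilde\pi_I^n(a)>3\eta>\zeta$, so $a$ is optimal given the later play in $\tilde\pi^n$. All of $i$'s later information sets are inactive, and each puts probability $1-O(\zeta)$ on actions that are optimal in the same sense. By backward induction, the local loss of $a$ is $O(\zeta)$.

If $I$ is active, so are its own predecessors. Thus $\sigma^n_i$ uses $(I,a)$ with probability at least $3\eta-O(\zeta)>2\eta$. By (2) and bounded convergence, a positive mass of types with $\|v-u_i\|_\infty\le\eta$ have lifetime frequencies of using $(I,a)$ that do not tend to zero. Choose one with nondegenerate payoffs and the negligible counts from Step 1.

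The age weights in (2) are at most $1/L$, and by balance the total weight on ages above $bL$ is at most $e^{-cb}$. So Theorem 2(a) also applies to lifetime frequencies. Applying it in turn to the predecessors of $I$, and then to $I$, shows that this type's $s^*$ uses $(I,a)$.

Every limit point of $\tilde\pi^n_{-i}$ agrees with $\lim\pi^n_{-i}$ outside the inactive sets. By Theorem 2(b) and the convergence of beliefs in Step 2, the local loss of $a$ against $\tilde\pi^n$ tends to zero under $v$. Under $u_i$ it is therefore at most $2\eta+o(1)$. ∎

### B.3 Proof of Theorem 1

(a) By weak convergence, the populations $F^k$ satisfy the hypothesis of Lemma 9 with some $\eta_k\to0$. Each limit outcome of $F^k$ is then within $1/k$ of the outcome of a $3\eta_k$-sequential profile. A convergent subsequence of these profiles gives a weakly sequential equilibrium with the required outcome.

(b) By Proposition 1(a), a weakly sequential equilibrium is a limit of profiles $\sigma$ that are $\epsilon$-perfect for payoffs $u'$, with $\epsilon\to0$ and $u'\to u$. Fix one such $\sigma$.

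For $s\in\mathbb S_i$, obtain $v^s$ from $u_i'$ by subtracting a penalty at every terminal node that $s$ does not allow. The penalty is $\epsilon$ if $s$ is a best reply to $\sigma$, and is sufficiently large otherwise. Every other strategy incurs the penalty with positive probability, so $s$ is the unique best reply under $v^s$. This remains true for all payoffs in a ball around $v^s$ of some radius at most $\epsilon$, and all profiles in a compact convex neighborhood $\mathcal B$ of $\sigma$ consisting of totally mixed profiles.

Let $F_i$ spread mass $\sigma_i(s)$ uniformly over the ball around $v^s$, with any priors in our class. Take any balanced sequence and any convergent sequence of profiles in $\mathcal B$. All scales are then of order $L$. By Lemma 1 and Theorem 2(a), almost every type in the ball around $v^s$ plays $s$ with lifetime frequency tending to one. So the right side of (2) converges to $\sigma$, and by compactness it does so uniformly on $\mathcal B$.

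For large $n$, the right side of (2) thus maps $\mathcal B$ into itself. Brouwer's theorem gives steady states in $\mathcal B$, and they converge to $\sigma$. Only a mass of at most $|\mathbb S_i|\epsilon$ has a large penalty, so the payoff distributions converge weakly to $u_i$ as $\epsilon\to0$.

(c) Combine (a) and (b) with Proposition 1(b). ∎

### B.4 Proof of Theorem 3

Every steady state satisfies $\sigma_i(s_i)\ge\sigma_j(s_j)$ for $(s_i,s_j)\in\mathcal P$. Comparability implies $|\mathbb S_i|=|\mathbb S_j|$, so (12) preserves these inequalities. The proof of Theorem 1(a) now gives the first claim.

For generic $u$, Proposition 1(b) lets us take the approximating profiles $\sigma$ to be $\epsilon$-perfect for $u$, with the same inequalities. Put $\boldsymbol\epsilon(s)=\min\{\sigma_i(s),\epsilon\}$ for $s\in\mathbb S_i$. These bounds are positive and tend to zero. They respect $\succsim$ because $\mathcal P$ includes every ranked pair. Each strategy that is not a best reply has probability exactly $\boldsymbol\epsilon(s)$, so $\sigma$ is an equilibrium of the constrained game. The limit is therefore a PCE. ∎
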